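# Integral one-cycles over finite fields and the Tate conjecture for surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety of dimension $d\ge 2$ over a finite field of characteristic $p$, and let $\ell\ne p$. We prove that every class in $H^{2d-2}(X,\mathbb Z_\ell(d-1))$ is pushed forward from a smooth projective surface. Hence the integral Tate conjecture for one-cycles over finite fields is equivalent to the Tate conjecture for divisors on surfaces. The latter therefore implies, away from $p$, Colliot-Thélène's local–global conjecture for zero-cycles over global function fields. We also show that the rational conjectures of Tate and Beilinson determine all higher Chow groups of one-cycles integrally, away from $p$.

## 1. Introduction

Throughout, $k=\mathbb F_q$ has characteristic $p$, $\ell\neq p$ is a prime, and a bar denotes base change to $\bar k$. Smooth varieties are equidimensional, but need not be connected.

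Milne [Mi1, Mi2] expressed the special values of the zeta function of a smooth projective $X/k$ through Weil-étale motivic cohomology. He showed that these groups are finitely generated under the Tate conjecture and a nilpotence hypothesis. One would like to know when they are actually groups of algebraic cycles.

For divisors this is classical. For zero-cycles it is the subject of class field theory and of Kato's conjecture, proved away from $p$ by Kerz and Saito [KS]. In codimension two it fails, already on fourfolds (see [SS]). For one-cycles, the *integral Tate conjecture* asks whether
$$\mathrm{cl}\colon CH_1(X)\otimes\mathbb Z_\ell\longrightarrow H^{2d-2}(X,\mathbb Z_\ell(d-1)),\qquad d=\dim X,\tag{1}$$
is surjective [CT, CK]. The cohomology here is that of $X$, not of $\bar X$.

Consider the following statement.

**(TS)** The Tate conjecture for divisors holds for all smooth projective surfaces over finite extensions of $k$.

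For a surface $S$, the cokernel of (1) is the torsion-free group $T_\ell\mathrm{Br}(S)$. So (TS) is exactly the case $d=2$ of the question.

### Previous results

- Schoen [Sc1] proved that (TS) implies the analogous surjectivity over $\bar k$. For $p>2$, $d\le4$ and almost all $\ell$, he also deduced surjectivity of Abel–Jacobi maps over $\bar k$ from the Tate conjecture [Sc2].
- Over $k$ itself, the best general result is due to Scavia and Suzuki [SS]. They show that (TS) implies surjectivity of (1) for *all but finitely many* $\ell$, if $p>2$ and $X$ lifts to $W(k)$. They remove the lifting hypothesis under a stronger form of the Tate conjecture.
- Unconditional results concern special varieties: conic bundles [PS], fibrations in rational surfaces [Ti], and the cube of the Fermat cubic curve [SS]. See also [RC] for rationally connected varieties.

### New results

Our first theorem is unconditional. It holds for all $\ell\ne p$, including $\ell=2$ and $p=2$.

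**Theorem A.** *Let $X/k$ be smooth projective of dimension $d\ge2$. There are a smooth projective surface $S/k$ and a morphism $f\colon S\to X$ such that*
$$f_*\colon H^2(S,\mathbb Z_\ell(1))\to H^{2d-2}(X,\mathbb Z_\ell(d-1))$$
*is surjective.*

**Theorem B.** *(TS) holds if and only if (1) is surjective for every smooth projective $X/k$ and every $\ell\ne p$. Moreover, (TS) implies the following.*

1. *For every smooth projective threefold $X/k$, the group $H^3_{\rm nr}(X,\mathbb Q_\ell/\mathbb Z_\ell(2))$ is divisible. It is zero if (1) is injective after tensoring with $\mathbb Q$, for example for abelian threefolds and products of three curves.*
2. *Let $V$ be smooth, projective and geometrically integral of dimension $m$ over the function field $K$ of a curve over $k$. Let $(z_v)\in\prod_vCH_0(V_{K_v})$ be orthogonal to $\mathrm{Br}(V)\{\ell\}$. Then for each $\nu$ there is $z\in CH_0(V)$ having, for every $v$, the same class as $z_v$ in $H^{2m}(V_{K_v},\mu_{\ell^\nu}^{\otimes m})$. In particular, if there is no Brauer–Manin obstruction to a zero-cycle of degree one, then $V$ has a zero-cycle of degree a power of $p$.*

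Colliot-Thélène and Kahn [CK, Question 5.4] asked whether the group in part 1 can be nonzero. According to [SS], examples were expected. Part 1 shows that any example would disprove the conjecture of Tate or that of Beilinson.

Part 2 is Colliot-Thélène's conjecture [CT]. Its last assertion needs every $\ell\neq p$, since the index of $V$ is automatically prime to almost all $\ell$.

The next theorem treats injectivity and higher Chow groups. It is an analogue of Kato's conjecture for one-cycles.

**Theorem C.** *Fix $\ell\neq p$ and $d_0$. Suppose that the cycle maps*
$$CH_1(X,i)\otimes\mathbb Z_\ell\longrightarrow H^{2d-2-i}(X,\mathbb Z_\ell(d-1)),\qquad i\ge0,\tag{2}$$
*become bijective after tensoring with $\mathbb Q$, for all smooth projective $X/k$ of dimension $d\le d_0$. Then they are bijective for all such $X$.*

Let **(TB)** be the statement that all smooth projective varieties over $k$ satisfy the Tate conjecture on orders of poles, and Beilinson's conjecture that rational and numerical equivalence agree with $\mathbb Q$-coefficients. By [Ja], this amounts to the hypotheses of [Mi2, Theorem 11] for all varieties and all codimensions.

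**Corollary D.** *Assume (TB).*

1. *The maps (2) are bijective. The groups $CH_1(Y,i)[1/p]$ are finitely generated over $\mathbb Z[1/p]$ for every quasi-projective $Y/k$.*
2. *If $\dim Y\le4$, all $CH_r(Y,i)[1/p]$ and all $K'_i(Y)[1/p]$ are finitely generated over $\mathbb Z[1/p]$. That is, Bass's conjecture holds for $Y$ away from $p$.*
3. *Let $X$ be smooth, projective and geometrically connected of dimension $d\geq 2$. Let $\rho$ be the rank of $\mathrm{Pic}\,X$, and let $\mathrm{Reg}$ be the determinant of the intersection pairing between $CH_1(X)/\mathrm{tors}$ and $\mathrm{Pic}(X)/\mathrm{tors}$. Up to sign and a power of $p$,*
$$\lim_{t\to q^{1-d}}(1-q^{d-1}t)^\rho Z(X,t)=\frac{|\mathrm{Pic}(X)_{\rm tors}|}{(q-1)\,|\mathrm{Br}\,X|\,\mathrm{Reg}}\ \prod_{i\ge0}\bigl|CH_1(X,i)[1/p]_{\rm tors}\bigr|^{(-1)^i}.$$

Part 3 rewrites Milne's formula at $s=d-1$ in terms of cycles. For $d=2$ it is the Artin–Tate formula. We do not prove (TS) or (TB), and we do not treat $\ell=p$.

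### Method and credit

A cohomology class defines an *affine* monodromy action on the space of hypersurface sections. The class dies on the complement of a section exactly when the Frobenius of that section has a fixed point. We construct a nonempty open set of group elements with a fixed point, and apply Chebotarev's theorem.

Producing Tate classes from orthogonal monodromy and Chebotarev's theorem is Schoen's idea [Sc1, Sc2]. Section 2 adapts the use of Eichler transformations on vanishing lattices from [Eb, Be]. Section 5 follows the strategy of [JS, KS] for zero-cycles, combined with Bondarko's Chow $t$-structure [Bo].

## 2. A lemma on reflection groups

Let $M$ be a finitely generated $\mathbb Z_\ell$-module with a symmetric $\mathbb Z_\ell$-valued bilinear form. We allow torsion and a radical $M^\perp$. A *root* is a vector $\delta$ with $(\delta,\delta)=-2$. Its reflection is $s_\delta(x)=x+(x,\delta)\delta$.

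An *$E_{10}$-configuration* consists of ten roots indexed by the Dynkin diagram $E_{10}$, with product $1$ for adjacent vertices and $0$ for non-adjacent ones.

Let $\Delta$ be a set of roots, $L$ its $\mathbb Z_\ell$-span, and $W\subset\mathrm{Aut}(M)$ the closed subgroup generated by its reflections. The form is even on $L$. Call $x\in M$ *unimodular* if $(x,L)=\mathbb Z_\ell$.

**Lemma 2.1.** *Suppose that $W\Delta=\Delta$, that $W$ is transitive on the image of $\Delta$ in $M/M^\perp$, and that $\Delta$ contains an $E_{10}$-configuration. Then:*

1. *$L$ contains two orthogonal hyperbolic planes $\Pi=\langle e,f\rangle$ and $\Pi'=\langle e',f'\rangle$.*
2. *If $x,y\in M$ are unimodular, $x-y\in L$ and $(x,x)=(y,y)$, then $y\in Wx$.*
3. *Every unimodular root in $L$ belongs to $\Delta$.*

*Proof.* Label the configuration so that $\delta_1,\dots,\delta_8$ form $E_8$, with highest root $\theta$, while $\delta_0$ is the affine vertex and $\delta_{-1}$ is the remaining one. Put $e=\delta_0+\theta$ and $f=e+\delta_{-1}$. These vectors are isotropic, orthogonal to $E_8$, and satisfy $(e,f)=1$. The even unimodular lattice $E_8\otimes\mathbb Z_\ell$ is isotropic, so it contains a hyperbolic plane $\Pi'$. This proves 1.

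For $w\in L\cap e^\perp$ define the Eichler transformation
$$\psi_{e,w}(x)=x+(x,e)w-(x,w)e-\tfrac12(w,w)(x,e)e .$$
The map $w\mapsto\psi_{e,w}$ is a continuous homomorphism, trivial on $\mathbb Z_\ell e$. Hence
$$L_0=\{w\in L\cap\Pi^\perp:\psi_{e,w}\in W\}$$
is a submodule. The reflection in $\delta_{-1}=f-e$ exchanges $e$ and $f$, so also $\psi_{f,w}\in W$ for $w\in L_0$.

Let $\delta$ be a root of $E_8$. Then $\delta\in\Delta$. Also $\delta+e\in\Delta$, since it is conjugate to $\delta_0=-\theta+e$ under the Weyl group of $E_8$. As $s_\delta s_{\delta+e}=\psi_{e,-\delta}$, we get $\Pi'\subset L_0$.

Identify $ae+bf+ce'+c'f'$ with the matrix $\left(\begin{smallmatrix}a&c\\-c'&b\end{smallmatrix}\right)$. For $w$ a multiple of $e'$ or of $f'$, the maps $\psi_{e,w}$ and $\psi_{f,w}$ are the elementary row and column operations, and they fix $(\Pi\oplus\Pi')^\perp$. Such operations make any matrix antidiagonal. Therefore:

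(†) Every $x\in M$ has a $W$-conjugate $x'\perp\Pi$ with $x'-x\in\Pi\oplus\Pi'$.

Put $L_1=\Pi\oplus L_0$. We claim that any $\delta\in\Delta$ with $(\delta,L_1)=\mathbb Z_\ell$ lies in $L_1$. The operations used in (†) preserve $L_1$, so we may assume $\delta\perp\Pi$. Then $s_\delta\psi_{e,w}s_\delta=\psi_{e,s_\delta w}$, so $s_\delta$ preserves $L_0$. Taking $w\in L_0$ with $(w,\delta)=1$ gives $\delta=s_\delta w-w\in L_0$, as claimed.

Thus each $\delta\in\Delta$ either lies in $L_1$ or satisfies $(\delta,L_1)\subset\ell\mathbb Z_\ell$. So $L_1+\ell L$ is $W$-stable. Each $\delta\in\Delta$ has a conjugate congruent to $\delta_0$ modulo $M^\perp$, and this conjugate lies in $L_1$ by the claim. Hence $L=L_1+\ell L$, and $L=L_1$ by Nakayama's lemma. In particular $\psi_{e,w}\in W$ for all $w\in L\cap e^\perp$.

Now let $x$ be unimodular. After applying (†), choose $w\in L_0$ with $(x,w)=-1$. Then $\psi_{f,w}(x)=x+f$. So in 2 we may assume $(x,e)=(y,e)=1$. Then $w=y-x$ lies in $L\cap e^\perp$ and satisfies $(x,w)+\frac12(w,w)=0$, whence $\psi_{e,w}(x)=y$. Part 3 is the case $x=\delta_0$. ∎

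## 3. A Lefschetz theorem over finite fields

Let $X/k$ be smooth projective of dimension $d\ge3$. Let $Y=\bigcup Y_i$ be a divisor such that each $Y_I=\bigcap_{i\in I}Y_i$ is smooth of codimension $|I|$ or empty. We set $Y_\emptyset=X$. A *stratum* is a connected component of some $\bar Y_I$. Assume:

(∗) Every stratum of dimension at least $4$ properly contains another stratum.

Let $j\colon X-Y\to X$ be the inclusion, and put
$$\mathcal K=\tau_{\le d-3}Rj_*\mathbb Z_\ell(d-1).$$
Its cohomology sheaves are $\mathcal H^c(\mathcal K)=\bigoplus_{|I|=c}\mathbb Z_\ell(d-1-c)_{Y_I}$ for $0\le c\le d-3$.

**Theorem 3.1.** *Let $\alpha\in H^{d+1}(X,\mathcal K)$. There are an extension $k'/k$ of degree prime to $\ell$ and an ample divisor $D\subset X_{k'}$, transversal to all strata, such that $\alpha$ vanishes on $X_{k'}-D$.*

Theorems A and B use only the case $d=3$, $Y=\emptyset$, $\mathcal K=\mathbb Z_\ell(2)$. In this section $T$ always denotes a stratum of dimension three.

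### 3.1. The affine action

Compose a projective embedding of $X$ with a Veronese embedding of large degree $n$, obtaining $X\subset P=\mathbb P^N$. Let $a,b$ be the projections of the incidence variety in $P\times P^\vee$ to $P$ and $P^\vee$. Let $u,v$ be the projections of its complement. For a complex $\mathcal F$ on $P$, put $J(\mathcal F)=Rv_*u^*\mathcal F$. There is a Gysin triangle
$$Rb_*a^*\mathcal F(-1)[-2]\to R\Gamma(\bar P,\mathcal F)\to J(\mathcal F)\to,\tag{3}$$
whose middle term is pulled back from $\operatorname{Spec}k$.

Let $P^\circ\subset P^\vee$ be the open set of hyperplanes transversal to all strata. Put $\pi=\pi_1(P^\circ)$ and $\bar\pi=\pi_1(\bar P^\circ)$. Apply smooth proper base change and purity to each stratum. This shows that $J(\mathcal K)$ has lisse cohomology on $P^\circ$, with stalks $H^*(\bar X-D,\mathcal K)$, where $D$ is the hyperplane section. These groups vanish above degree $d$ by Artin's affine vanishing theorem. Put
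$$H=H^d(\bar X-D,\mathcal K).$$

Let $\mathcal C$ be the cone of
$$(\mathrm{Gysin},\alpha)\colon Rb_*a^*\mathcal K(-1)[-2]\oplus\mathbb Z_\ell[-d-1]\to R\Gamma(\bar X,\mathcal K),$$
and let $M$ be the stalk of $\mathcal H^d(\mathcal C)$. We obtain an exact sequence of $\pi$-modules
$$0\to H\to M\xrightarrow{\ \mu\ }\mathbb Z_\ell\to0 .$$
At a closed point $s\in P^\circ$, its extension class is, up to sign, the restriction of $\alpha$ to
$$H^{d+1}(X_{k(s)}-D_s,\mathcal K)=H^1(k(s),H).$$
Put $\mathbb A=\mu^{-1}(1)$. **It suffices to find a closed point of degree prime to $\ell$ whose Frobenius has a fixed point in $\mathbb A$.**

The boundary map of the cone, followed by the projection to the top cohomology sheaf of $\mathcal K$, gives
$$\rho=(\rho_T)\colon M\to H^{d-1}(D,\mathcal K(-1))\to\bigoplus_TH^2(T\cap D,\mathbb Z_\ell(1))/\mathrm{tors}.$$
Define $(x,y)_T=\rho_T(x)\cdot\rho_T(y)$ and $(x,y)=\sum_T(x,y)_T$. The group $\pi$ permutes the $T$, and $(gx,gy)_{gT}=(x,y)_T$.

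Let $V_T$ be the kernel of $H^2(T\cap D,\mathbb Q_\ell(1))\to H^4(T,\mathbb Q_\ell(2))$, and let $V=\bigoplus V_T$. The intersection form on $V_T$ is nondegenerate by hard Lefschetz [De]. By affine vanishing, $H$ surjects onto $\bigoplus H^3(T-D,\mathbb Z_\ell(2))$. So $\rho(H_{\mathbb Q})=V$.

Let $t\colon M_{\mathbb Q}\to V$ be $\rho$ followed by orthogonal projection. We get an exact sequence of $\pi$-modules
$$0\to R\to M_{\mathbb Q}\xrightarrow{(t,\mu)}V\oplus\mathbb Q_\ell\to0,\qquad R=\ker(\rho|H_{\mathbb Q}).\tag{4}$$

The space $R$ is built from subquotients of the groups $H^3(T,\mathbb Q_\ell(2))$, and of the groups $H^m(Z-D,\mathbb Q_\ell(m-1))$ for strata $Z$ of dimension $m\ge4$. Their weights are $-1$, $2-m$ and $3-m$. Hence *no Frobenius element has eigenvalue $1$ on $R$*.

### 3.2. Vanishing cycles

We recall Picard–Lefschetz theory in a form valid in all characteristics [SGA7, XV, XVII, XVIII].

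Take a proper flat family of surfaces over a regular strictly henselian base, with smooth generic fibre. Suppose the only singularity of the closed fibre is a node. Near the node, the family has an equation
$$xy+z^2+\beta z+\gamma=0,$$
with $\beta,\gamma$ in the maximal ideal of the base. Over the double cover $r^2+\beta r+\gamma=0$, blowing up $(x,z-r)$ gives a simultaneous resolution, as an algebraic space. Local monodromy therefore factors through the group of this cover.

The class of the exceptional curve cospecializes to the *vanishing cycle* $\delta$ in $H^2(-,\mathbb Z_\ell(1))/\mathrm{tors}$ of the geometric generic fibre. It is a root, defined up to sign. If the total space is regular, then $\gamma$ is a regular parameter, the cover is ramified, and its involution acts as $s_\delta$. Over a trait, the cone of the specialization map on cohomology is free of rank one, concentrated in degree two.

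For each $T$, the dual variety $T^\vee$ is an irreducible hypersurface, whose general point gives a section of $T$ with a single node. So the vanishing cycles of $T\cap D$ form one $\bar\pi$-orbit. Their reflections topologically generate the image of $\bar\pi$ on $H^2(T\cap D,\mathbb Z_\ell(1))/\mathrm{tors}$, by purity of the branch locus and simple connectedness of $\bar P^\vee$.

**Lemma 3.2.** *The vanishing cycles of $T\cap D$ contain an $E_{10}$-configuration.*

*Proof. Step 1: quartic surfaces.* The primitive lattice of a complex quartic surface is the sum of $\langle-4\rangle$, two hyperbolic planes and two copies of $E_8(-1)$. Every root in its unimodular part is a vanishing cycle [Be, Eb]. So the assertion holds for complex quartics. We transfer it to quartics over $\bar k$.

Lift a Lefschetz pencil of quartics over $\bar k$ to a pencil over $O=W(\bar k)$ that is also Lefschetz in characteristic zero. Over the open subset of $\mathbb P^1_O$ parametrizing smooth fibres, take the connected Galois cover defined by the monodromy on $H^2(-,\mu_{\ell^\nu})$. Let $\Gamma\to\mathbb P^1_O$ be its normalization.

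Near a critical point in the special fibre, $\Gamma$ is étale-locally a disjoint union of copies of the base or of the double cover $r^2+\beta r+\gamma=0$. This double cover is smooth over $O$, because $\gamma$ is a uniformizer on the special fibre. Thus $\Gamma$ is smooth, proper and connected over $O$. By Stein factorization, its geometric fibres are connected.

It follows that the two geometric monodromy groups agree modulo every $\ell^\nu$. A nodal fibre in characteristic zero and its reduction give the same reflection, namely the involution of the local double cover. Hence the orbit of a vanishing cycle in characteristic $p$ contains an $E_{10}$-configuration.

*Step 2: degeneration to a quartic.* Choose a point $o\in T$. On an affine neighbourhood $T^\circ$, choose étale coordinates $x,y,z$ whose only common zero is $o$. We take them to be affine-linear functions for the original embedding. After dehomogenizing, each form of degree $n$ is uniquely $g(x,y,z)+h$, where $\deg g\le4$ and $h|_T$ vanishes to order at least $5$ at $o$.

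Let $B$ be the space of triples $(\epsilon,g,h)$ with $g\neq0$. On the scheme
$$\{x=\epsilon x',\ y=\epsilon y',\ z=\epsilon z'\}\subset T^\circ\times\mathbb A^3\times B,$$
which is smooth over $B$, the function $h$ is divisible by $\epsilon^5$. The equation
$$g(x',y',z')+\epsilon^{-4}h=0$$
defines a flat family of surfaces $\phi\colon\mathcal S\to B$. For $\epsilon=0$ the fibre is the affine surface $g=0$. For $\epsilon\ne0$ it is $T^\circ\cap D$, and every $D$ not containing $T$ occurs.

Let $\eta$ be the generic point of $B$, and $\xi$ that of $\{\epsilon=0\}$. Choose $b_0=(0,g,h)$ such that the projective quartic defined by $g$ is singular only at the origin, where it has a node. Strictly henselize at $b_0$, pass to the double cover, and resolve this node simultaneously. The exceptional curve over $b_0$ defines a section $c$ of $R^2\phi_!\mathbb Z_\ell(1)$ for the resolved family.

The value $c_{\bar\xi}$ maps to a vanishing cycle of the generic quartic. Next consider the generic point of the locus where $g$ is singular at the origin. There $T\cap D$ has a single node, at $o$, and $c$ is again the class of the exceptional curve. So $c_{\bar\eta}$ maps to a vanishing cycle of $T\cap D$.

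The cospecialization map $H^2_c(\mathcal S_{\bar\xi})\to H^2_c(\mathcal S_{\bar\eta})$ sends $c_{\bar\xi}$ to $c_{\bar\eta}$. It preserves intersection numbers, since cup product and trace are morphisms of sheaves. It is equivariant for the decomposition group at $\xi$, which surjects onto the Galois group of $\xi$.

By Step 1, ten Galois conjugates of $c_{\bar\xi}$ form an $E_{10}$-configuration. So do the corresponding conjugates of $c_{\bar\eta}$. ∎

**Lemma 3.3.** *For each $T$ there is a root $\delta\in H$ such that $\rho_T(\delta)$ is a vanishing cycle, $\rho_{T'}(\delta)=0$ for $T'\ne T$, and some $\sigma\in\bar\pi$ acts on all of $M$ as $s_\delta$.*

*Proof.* For $n$ large, a general hyperplane tangent to $T$ is transversal to all other strata. Take a general trait through this point of $P^\vee$. Let $\sigma$ be an inertia element acting on the cohomology of $T\cap D$ as the reflection in a vanishing cycle $\delta_1$.

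Among the strata only $T$ contributes vanishing cohomology to $\mathcal C$, and its contribution is free of rank one. Hence $\sigma-1$ on $M$ factors through a submodule of $\mathbb Z_\ell$. So $\sigma x-x=\lambda(x)\delta$ for a surjective linear form $\lambda\colon M\to\mathbb Z_\ell$ and some $\delta\in H$. Applying $\rho$ gives
$$\lambda(x)\rho(\delta)=(\rho(x)\cdot\delta_1)\,\delta_1 .$$

By Lemma 3.2 there is a vanishing cycle $\delta_2$ with $\delta_1\cdot\delta_2=1$. It lies in $\rho(H)$, since vanishing cycles have zero Gysin image in $T$. Take $x$ with $\rho(x)=\delta_2$ and pair the displayed identity with $\delta_2$. This shows that $\lambda(x)$ is a unit. After rescaling $\delta$ by this unit, we have $\rho(\delta)=\delta_1$ and $\lambda=(\,\cdot\,,\delta)$. ∎

Let $\Delta_T$ be the $\bar\pi$-orbit of this $\delta$. Let $L_T$ be its span, and $W_T$ the closed group generated by its reflections. The hypotheses of Lemma 2.1 hold: transitivity modulo $M^\perp\supset\ker\rho$ follows because reflections generate the monodromy of $T\cap D$. The modules $L_T$ are mutually orthogonal.

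### 3.3. The vanishing cycles generate

**Lemma 3.4.** *For $n$ large, $H=\sum_TL_T$.*

*Proof.* We work over $\bar k$ with coefficients $\Lambda=\mathbb F_\ell$, and omit twists. For a perverse sheaf $\mathcal F$ on $P$, put
$$\Phi(\mathcal F)={}^pH^0(J(\mathcal F)[N]).$$
Since $v$ is affine, $J(\mathcal F)[N]$ lies in perverse degrees $\le0$, and $\Phi$ is right exact.

We use Brylinski's theorem on the Radon transform ([Br, 5.5], [KW, Ch. IV]). In view of (3), it says two things:

- The other perverse cohomology sheaves of $J(\mathcal F)[N]$ are constant.
- $\Phi$ induces an equivalence between the categories of perverse sheaves on $P$ and on $P^\vee$, each taken modulo constant sheaves.

Its proof uses only Radon inversion and affine vanishing, and applies with coefficients $\Lambda$.

The sheaf $\Phi(\mathcal F)$ has no nonzero constant quotient. Indeed, $\mathrm{Hom}(\Phi(\mathcal F),\Lambda[N])$ is dual to
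$$H^{2N}(P^\vee,J(\mathcal F))=H^{2N}(P,\mathcal F)=0 .$$
So for a stratum $Z$ of dimension $m\ge3$, the sheaf $\Phi(\Lambda_Z[m])$ has a simple nonconstant quotient $\Phi_Z$ with constant kernel.

We check that $\Phi_Z$ has full support for $n$ large. Put $J_Z=J(\Lambda_Z[m])[N]$. Then $H^{-N}(P^\vee,J_Z)=H^m(Z,\Lambda)$. The negative perverse cohomology sheaves of $J_Z$ are constant, with stalks $H^i(Z-D,\Lambda)$ for $i<m$. By weak Lefschetz their dimensions are bounded independently of $n$. Hence $\dim H^{-N}(P^\vee,\Phi(\Lambda_Z[m]))$ is bounded, and so is the rank of the constant kernel. On the other hand, the generic rank $\dim H^m(Z-D,\Lambda)$ tends to infinity with $n$, as $|\chi(Z-D)|$ does. This proves full support.

Now let $\mathcal P=(\mathcal K\otimes^L\Lambda)[d]$. It is perverse, with composition factors $\Lambda_Z[\dim Z]$ for the strata of dimension at least $3$. The generic stalk of $\Phi(\mathcal P)$ is $H/\ell H$, and all composition factors of $\Phi(\mathcal P)$ have full support.

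Suppose $\sum L_T\ne H$. Then $H/\ell H$ has an irreducible $\bar\pi$-quotient $Q$ in which all $L_T$ vanish. By full support, the intermediate extension of $Q[N]$ is a quotient of $\Phi(\mathcal P)$. It is therefore nonconstant, and so is some $\Phi_Z$. Since $\mathcal P$ has no constant composition factor, the equivalence gives a surjection
$$\varphi\colon\mathcal P\to\Lambda_Z[m],\qquad m=\dim Z.$$

*Suppose $m\ge4$.* By (∗), $Z$ meets some $Y_i$ that does not contain it. Restrict to the open subset of $X$ where at most $d-3$ of the divisors meet. This subset meets $Z\cap Y_i$, and on it $\mathcal P=Rj_*\Lambda[d]$.

Let $\iota$ be the inclusion of the complement of $Y_i$. The functor $R\iota_*\iota^*$ is exact on perverse sheaves and fixes $\mathcal P$. Applying it to $\varphi$ shows that $\Lambda_Z[m]\to R\iota_*\iota^*\Lambda_Z[m]$ is surjective. But its cokernel is $\Lambda_{Z\cap Y_i}[m-1]\ne0$, a contradiction.

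*Suppose $Z=T$.* Then $Q$ is isomorphic to the quotient of $H^3(T-D,\Lambda)$ by a trivial subrepresentation. Choose $\delta_1,\delta_2\in\Delta_T$ with $(\delta_1,\delta_2)=1$. In the quotient $H^3(T-D,\Lambda)$ of $H$ we have
$$(s_{\delta_2}-1)(s_{\delta_1}-1)\delta_2=\delta_2\ne0 .$$
So $(s_{\delta_1}-1)\delta_2$ is not invariant, and $s_{\delta_1}$ acts nontrivially on $Q$. This contradicts the vanishing of $L_T$ in $Q$. ∎

### 3.4. Proof of Theorem 3.1

Let $F\in\pi$ be the Frobenius of a closed point of degree prime to $\ell$. Let $G\subset\bar\pi$ be the subgroup of elements that act on $M$ through the group generated by the $W_T$. It acts trivially on $R$. So no element of $GF$ has eigenvalue $1$ on $R$.

**Step 1: an element of $GF$ has a fixed point.** Take the planes $\Pi_T=\langle e_T,f_T\rangle$ and $\Pi'_T=\langle e'_T,f'_T\rangle$ in $L_T$ given by Lemma 2.1. By orthogonal projection, choose $x'\in\mathbb A$ orthogonal to all of them. Put
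$$x=x'+\sum_T(a_Te_T+f_T).$$
Then $(x,x)_T=(x',x')_T+2a_T$. Choose $a_T$ so that this equals $0$ if $(x',x')_T\in2\mathbb Z_\ell$, and $1$ otherwise.

By Lemma 3.4 each form $(\,,)_T$ is even on $H$. So $(y,y)_T$ modulo $2\mathbb Z_\ell$ is independent of $y\in\mathbb A$. Since $(Fx,Fx)_T=(x,x)_{F^{-1}T}$, our normalization gives
$$(Fx,Fx)_T=(x,x)_T\quad\text{for all }T.$$
Also $(x,L_T)=\mathbb Z_\ell$ for all $T$, and therefore
$$(Fx,L_T)=(Fx,H)_T=(x,H)_{F^{-1}T}=\mathbb Z_\ell .$$

By Lemma 3.4, write $Fx=x+\sum h_T$ with $h_T\in L_T$. The two displays show that $x+h_T$ is unimodular for $L_T$ and has the same square as $x$. Lemma 2.1 gives $w_T\in W_T$ with $w_T(x+h_T)=x$. As $w_T$ fixes $L_{T'}$ pointwise for $T'\neq T$, the product of the $w_T$ sends $Fx$ to $x$. So some $g\in GF$ fixes $x$.

**Step 2: minimizing the fixed space.** Among the $g\in GF$ fixing $x$, choose one with $\dim V^g$ minimal. Write $t(x)=\sum t_T$ with $t_T\in V_T$. We claim that
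$$V^g\subset\bigoplus_T\mathbb Q_\ell\,t_T.\tag{5}$$

Write $L_T\cap x^\perp=\Pi'_T\oplus L'$, an orthogonal sum. For $w\in L'$ and $c\in\mathbb Z_\ell^\times$, the vector
$$w+c\,e'_T-c^{-1}\bigl(1+\tfrac12(w,w)\bigr)f'_T$$
is a unimodular root, and so lies in $\Delta_T$. These roots span $(L_T\cap x^\perp)_{\mathbb Q}$. Their images therefore span $t_T^\perp\subset V_T$.

If (5) fails, there is thus a $\delta\in\Delta_T$, for some $T$, that is orthogonal to $x$ but not to $V^g$. Then $s_\delta g$ fixes $x$. Suppose $y\in V$ is fixed by $s_\delta g$. Then $gy-y=(y,\delta)\delta$ in $V$. The image of $g-1$ is orthogonal to $V^g$, so $(y,\delta)=0$ and $gy=y$. Hence $V^{s_\delta g}=V^g\cap\delta^\perp$, contradicting minimality. This proves (5).

For an orbit $\mathcal O$ of $g$ on the set of $T$, put $V_{\mathcal O}=\bigoplus_{T\in\mathcal O}V_T$. Since $g$ permutes the $t_T$, (5) gives $\dim V_{\mathcal O}^g\le1$.

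**Step 3: the fixed point persists.** Every isometry $h$ of a nondegenerate quadratic space over $\mathbb Q_\ell$ satisfies
$$\det h=(-1)^{\operatorname{rank}(h-1)}.$$
Let $g'\in\pi$ be close to $g$. It permutes the $T$ in the same way and has the same determinant on each $V_{\mathcal O}$. So $\dim V_{\mathcal O}^{g'}$ has the same parity as $\dim V^g_{\mathcal O}$. By semicontinuity it is no larger. Since $\dim V^g_{\mathcal O}\le1$, the two are equal.

Moreover, $g'$ has no eigenvalue $1$ on $R$. By (4), the kernel of $g'-1$ on $M_{\mathbb Q}$ has constant dimension for $g'$ near $g$, and hence varies continuously. So $g'$ fixes a vector of $M_{\mathbb Q}$ that has $\mu=1$ and is close to $x$.

Choose $\nu$ such that $\ell^\nu M$ is torsion-free. For $g'$ close enough to $g$, this vector is the image of some $y\in x+\ell^\nu H$, and $g'x-x\in\ell^\nu M$. Then $g'y-y$ is a torsion element of $\ell^\nu M$, so it is zero.

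Thus every element of a neighbourhood of $g$ has a fixed point in $\mathbb A$. Shrink the neighbourhood so that the degree map $\pi\to\hat{\mathbb Z}\to\mathbb Z/\ell$ is constant on it. By Chebotarev's theorem it contains the Frobenius of a closed point, and this point has degree prime to $\ell$. ∎

## 4. Proofs of Theorems A and B

**Proof of Theorem A.** The target is finitely generated and $S$ may be disconnected. So it suffices to treat one class $\alpha$. We may extend $k$ by any degree prime to $\ell$, since pull-back followed by push-forward multiplies $\alpha$ by that degree.

If $d>3$, choose a smooth hyperplane section $D$. The affine variety $X-D$ has cohomological dimension at most $d+1<2d-2$. So $\alpha$ comes from $H^{2d-4}(D,\mathbb Z_\ell(d-2))$, and we use induction.

If $d=3$, apply Theorem 3.1 with $Y=\emptyset$. By the Gysin sequence, $\alpha$ comes from $H^2(D,\mathbb Z_\ell(1))$. The case $d=2$ is trivial. ∎

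**Proof of Theorem B.** The equivalence follows from Theorem A and the compatibility of cycle classes with push-forward. The cases $d\le 1$ are trivial.

*Part 1.* By [CK, Théorème 2.2], the quotient of $H^3_{\rm nr}=H^3_{\rm nr}(X,\mathbb Q_\ell/\mathbb Z_\ell(2))$ by its maximal divisible subgroup is the torsion of the cokernel of (1). So $H^3_{\rm nr}$ is divisible. Consider the Bloch–Ogus sequence
$$H^3(X,\mathbb Q_\ell/\mathbb Z_\ell(2))\to H^3_{\rm nr}\to CH^2(X)\otimes\mathbb Q_\ell/\mathbb Z_\ell\to H^4(X,\mathbb Q_\ell/\mathbb Z_\ell(2)).$$
The first group is finite by weights. If the surjection (1) has torsion kernel, the last map is injective. Then $H^3_{\rm nr}$ is finite and divisible, hence zero. The stated examples satisfy this hypothesis by [Ka].

*Part 2.* We use the duality argument of Saito [Sa] and Colliot-Thélène [CT, Proposition 3.2], with an alteration in place of a smooth model.

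By Gabber's theorem [ILO, Exp. X, Theorem 2.1], a projective model of $V$ over the curve has an alteration $\mathcal X$, of degree $e$ prime to $\ell$, that is smooth and projective over $k$. Let $f\colon V'=\mathcal X_K\to V$ be the induced map of regular schemes.

Move each $z_v$ into the locus over which $f$ is finite flat, and put $z'_v=f^*z_v$. By the projection formula, $(z'_v)$ is orthogonal to $H^2(V',\mathbb Q_\ell/\mathbb Z_\ell(1))$ under the Brauer–Manin pairing. The closure of $z_v'$ in $\mathcal X_{\mathcal O_v}$ has a class in $H^{2m}(\mathcal X_v,\mathbb Z_\ell(m))$, where $\mathcal X_v$ is the closed fibre.

By Poincaré duality on $\mathcal X$, the dual of the localization sequence
$$H^2(V',\mathbb Q_\ell/\mathbb Z_\ell(1))\to\bigoplus_vH^3_{\mathcal X_v}(\mathcal X,\mathbb Q_\ell/\mathbb Z_\ell(1))\to H^3(\mathcal X,\mathbb Q_\ell/\mathbb Z_\ell(1))$$
is an exact sequence
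$$H^{2m}(\mathcal X,\mathbb Z_\ell(m))\to\prod_vH^{2m}(\mathcal X_v,\mathbb Z_\ell(m))\to H^2(V',\mathbb Q_\ell/\mathbb Z_\ell(1))^\vee .$$
On classes of local cycles, the second map is the Brauer–Manin pairing, up to sign. So our local classes come from a global class.

By surjectivity of (1), this class is congruent modulo $\ell^\nu$ to the class of a one-cycle $z'$ on $\mathcal X$. Take $z=e'f_*(z'|_{V'})$, where $ee'\equiv1\pmod{\ell^\nu}$. Finally, if the $z_v$ have degree one, then $\deg z\equiv1\pmod\ell$, so $\ell$ does not divide the index of $V$. ∎

## 5. Proof of Theorem C

We prove the theorem for cycles of any fixed dimension $r\le1$, that is, for the maps
$$CH_r(X,i)\otimes\mathbb Z_\ell\to H^{2n-i}(X,\mathbb Z_\ell(n)),\qquad n=d-r.$$
Only $r=1$ needs Theorem 3.1.

### 5.1. Truncated étale cohomology

We work in Voevodsky's category $DM(k,\mathbb Z_\ell)$, with arbitrary sums and with the Tate twist inverted. For an object $\mathsf T$ and a smooth $U$, write
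$$\mathsf T^{j,n}(U)=\mathrm{Hom}(M(U),\mathsf T(n)[j]).$$
For a function field $F$, let $\mathsf T^{j,n}(F)$ be the colimit over its smooth models. These groups have Gysin sequences and transfers. In particular, restriction to an extension of $F$ of degree prime to $\ell$ is injective.

The unit $\mathbf 1$ represents motivic cohomology tensored with $\mathbb Z_\ell$. Let $\mathsf A$ represent $\ell$-adic étale cohomology. It is the homotopy limit of the objects representing étale cohomology modulo $\ell^\nu$.

The objects $M(X)(n)[2n]$, for $X$ smooth projective and $n\in\mathbb Z$, are compact and have no morphisms of positive degree between them. Truncation for the $t$-structure they generate (see [Bo]) gives a triangle $\mathsf E\to\mathsf A\to\mathsf B\to$. For $X$ *smooth projective* it satisfies
$$\mathsf E^{j,n}(X)=0\quad(j>2n),\qquad\mathsf B^{j,n}(X)=0\quad(j\le2n).\tag{6}$$
In the complementary ranges these groups equal $H^j(X,\mathbb Z_\ell(n))$.

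The cycle map $\mathbf 1\to\mathsf A$ factors through $\mathsf E$. Let $\mathsf C$ be the cone of $\mathbf 1\to\mathsf E$. Motivic cohomology vanishes for $j>2n$. So our hypothesis says that $\mathsf C^{*,d-r}(X)$ is torsion for $X$ smooth projective of dimension $d\le d_0$. We must show that it is zero.

### 5.2. Function fields

By Gabber's theorem, any class over a function field is defined, after an extension of degree prime to $\ell$, on some $U=X-Y$ with $X$ smooth projective and $Y$ a strict normal crossings divisor. Adding general hyperplane sections to $Y$, over a constant field extension of degree prime to $\ell$, we can arrange (∗).

For an open $X'\subset X$, Mayer–Vietoris expresses $R\Gamma(X'-Y,\mathsf T(n))$ as the total complex of the cube $I\mapsto R\Gamma_{Y_I}(X',\mathsf T(n))$. Let $\mathrm{Fil}_m(X',\mathsf T)$ be the part with $|I|\le m$. By purity,
$$H^j(\mathrm{gr}_c(X',\mathsf T))=\bigoplus_{|I|=c}\mathsf T^{j-c,\,n-c}(Y_I\cap X').\tag{7}$$
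The same construction on sheaves filters $Rj_*\mathbb Z_\ell(n)$, with $c$-th graded piece concentrated in degree $c$. Hence
$$\mathrm{Fil}_m(X',\mathsf A)=R\Gamma(X',\tau_{\le m}Rj_*\mathbb Z_\ell(n)).$$

The next lemma is unconditional.

**Lemma 5.1.** *Let $F/k$ be finitely generated of transcendence degree $d$, and let $n\ge d-1$.*

1. *$\mathsf E^{j,n}(F)=0$ for $j\ge n+2$.*
2. *$\mathsf B^{j,n}(F)=0$ for $j\le n$, and $\mathsf B^{n+1,n}(F)$ is torsion-free.*

*Proof.* 1. Let $\gamma\in\mathsf E^{j,n}(U)$ with $U=X-Y$ as above, and put $m=2n-j$. By (6) and (7), $H^j(\mathrm{gr}_c(X,\mathsf E))=0$ for $c>m$. So $\gamma$ lifts to some $\tilde\gamma\in H^j(\mathrm{Fil}_m(X,\mathsf E))$, and we may assume $m\ge0$. Let $\alpha$ be the image of $\tilde\gamma$ in $H^j(\mathrm{Fil}_m(X,\mathsf A))$.

After a constant field extension of degree prime to $\ell$, the class $\alpha$ vanishes on $X-D$ for some ample $D$ transversal to all strata. For $j\ge d+2$ this follows from affine vanishing. Otherwise $n=d-1$, $j=d+1$ and $m=d-3$, and it is Theorem 3.1.

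For $|I|=c\le m$ we have $j-c\le2(n-c)$. So by (6) the outer terms of the exact sequence
$$\mathsf B^{j-1-c,\,n-c}(Y_I)\to\mathsf B^{j-1-c,\,n-c}(Y_I-D)\to\mathsf B^{j-2-c,\,n-c-1}(Y_I\cap D)$$
vanish. Thus $H^{j-1}(\mathrm{Fil}_m(X-D,\mathsf B))=0$. Consequently
$$H^j(\mathrm{Fil}_m(X-D,\mathsf E))\to H^j(\mathrm{Fil}_m(X-D,\mathsf A))$$
is injective. So $\tilde\gamma$ vanishes on $X-D$, and $\gamma$ vanishes on $U-D$.

2. It suffices to prove the assertions for $U=X-Y$. Let $j\le n+1$ and $|I|=c$. The group $\mathsf B^{j-c,n-c}(Y_I)$ is zero unless $j>2n-c$, which forces $c\ge n$. In that case it equals $H^{j-c}(Y_I,\mathbb Z_\ell(n-c))$.

For $c>n$ this group is zero, since the degree is at most $0$ and the twist is nonzero. For $c=n$ we must have $j=n+1$, and the group is $H^1(Y_I,\mathbb Z_\ell)$, which is torsion-free. By (7), $\mathsf B^{j,n}(U)=0$ for $j\le n$, and $\mathsf B^{n+1,n}(U)$ embeds in a sum of such torsion-free groups. ∎

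### 5.3. Conclusion

We show by induction on $d\le d_0$ that $\mathsf C^{*,n}(U)=0$ for every smooth $U$ of dimension $d$, where $n=d-r$.

Let $U$ be connected, with function field $F$. The induction hypothesis and the Gysin sequences give $\mathsf C^{*,n}(U)=\mathsf C^{*,n}(F)$. The same holds for a smooth projective model of an extension of $F$ of degree prime to $\ell$. By our hypothesis and injectivity of restriction, $\mathsf C^{*,n}(F)$ is therefore torsion.

The motivic cohomology of $F$ in weight $n$ vanishes above degree $n$. So Lemma 5.1(1) gives $\mathsf C^{j,n}(F)=0$ for $j\ge n+2$.

For $j\le n$, consider the maps
$$(\mathbf 1/\ell)^{j,n}(F)\to(\mathsf E/\ell)^{j,n}(F)\to H^j(F,\mu_\ell^{\otimes n}).$$
The second is bijective by Lemma 5.1(2). The composite is bijective by the Bloch–Kato conjecture, in its Beilinson–Lichtenbaum form [Vo, GL]. Also $(\mathbf 1/\ell)^{n+1,n}(F)=0$. Hence $(\mathsf C/\ell)^{j,n}(F)=0$ for $j\le n$.

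It follows that $\mathsf C^{j,n}(F)$ has no $\ell$-torsion for $j\le n+1$. Being a torsion $\mathbb Z_\ell$-module, it is zero. ∎

## 6. Proof of Corollary D

Under (TB), the higher Chow groups $CH_r(X,i)$ of a smooth projective $X$ are torsion for $i>0$ [Ge1]. The groups $H^j(X,\mathbb Q_\ell(n))$ vanish for $j<2n$ by weights. For $i=0$ the rational cycle maps are bijective. So Section 5 applies for every $r\le1$ and every $\ell\ne p$.

*Part 1.* For $j\le2n$, the torsion of $H^j(X,\mathbb Z_\ell(n))$ is finite, and it is zero for almost all $\ell$, by the Weil conjectures and [Ga]. So for $r\le1$ the torsion of $CH_r(X,i)[1/p]$ is finite. Modulo torsion, $CH_r(X,i)$ is zero for $i>0$, and is the finitely generated group of numerical classes for $i=0$.

For general $Y$ we use induction on the dimension. By localization we may replace $Y$ by a small smooth connected open subset. By Gabber's theorem, this subset has finitely many finite flat covers that are open in smooth projective varieties and whose degrees have greatest common divisor a power of $p$. The groups of these covers are finitely generated, by localization and induction. After inverting $p$, the group of $Y$ is a direct summand of their sum.

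*Part 2.* The same reduction preserves the bound on dimension, so let $X$ be smooth projective with $d\le4$. The case $r\le1$ has just been treated. If $r\ge2$, the codimension $n$ is at most $2$.

By Bloch–Kato, $H^j(X,\mathbb Z(n))[1/p]$ injects into étale motivic cohomology for $j\le n+2$. This covers all $j\le2n$. In these degrees étale motivic cohomology injects into Weil-étale cohomology, by the exact sequence of [Ge2] and the vanishing of $H^{j-2}(X,\mathbb Q(n))$. The Weil-étale groups are finitely generated by [Mi2, Theorem 11].

The assertion for $K'_i(Y)$ follows from the motivic spectral sequence, which has finitely many nonzero terms in each total degree.

*Part 3.* Write $H^j=H^j(X,\mathbb Z_\ell(d-1))$. By [Mi1, Theorem 0.1], the $\ell$-part of the limit is
$$\frac{|\ker\epsilon|}{|\operatorname{coker}\epsilon|}\prod_{j\ne2d-2,\,2d-1}|H^j|^{(-1)^j},$$
where $\epsilon\colon H^{2d-2}\to H^{2d-1}$ is cup product with the generator of $H^1(k,\mathbb Z_\ell)$.

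Theorem C identifies $H^j$ for $j\le2d-2$. By Poincaré duality and the Kummer sequence, the groups $H^{2d+1}$, $H^{2d}$ and $H^{2d-1}_{\rm tors}$ are dual to the $\ell$-primary torsion of $k^\times$, $\mathrm{Pic}\,X$ and $\mathrm{Br}\,X$ respectively. Likewise $H^{2d-1}/\mathrm{tors}=\mathrm{Hom}(\mathrm{Pic}\,X,\mathbb Z_\ell)$, and modulo torsion $\epsilon$ is the intersection pairing. So the first factor is the $\ell$-part of
$$\frac{|H^{2d-2}_{\rm tors}|}{|\mathrm{Br}\,X|\cdot\mathrm{Reg}} .$$
Taking the product over all $\ell\ne p$ gives the formula. ∎
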